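\documentclass[conference]{IEEEtran}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\RR}{\mathcal R}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\tet}{\mathbin{\uparrow\uparrow}}
\newcommand{\tower}{\mathrm{tower}}
\newcommand{\TOWER}{\textsf{TOWER}}
\newcommand{\PSPACE}{\textsf{PSPACE}}
\newcommand{\EXPSPACE}{\textsf{EXPSPACE}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\rep}[1]{\textbf{repeat }#1\textbf{ times }}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{The zeroness problem for polynomial recursive sequences, and simple recursions}
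\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A \emph{polynomial recursive sequence} is a coordinate of the orbit of a point under a polynomial map. Its \emph{zeroness problem} asks whether every term vanishes. The known bounds are Ackermannian time and \PSPACE-hardness, and it has been asked whether there is an elementary algorithm.

We show that zeroness is in \TOWER, hence primitive recursive, and that the same holds for consistency of multivariate polynomial recursions. Over the field $\Fp(t)$ both problems are \TOWER-complete, so there the question has a negative answer.

Over the rationals we prove \EXPSPACE-hardness, and we give an elementary algorithm for maps with constant nonzero Jacobian determinant. We do not settle the question for arbitrary maps over the rationals. We show, however, that a positive answer would prove that the permanent has no uniform arithmetic formulas of logarithmic depth.

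Finally, we prove the conjecture of Clemente, Donten-Bury, Mazowiecki, and Pilipczuk that every rational recursive sequence satisfies a single rational recursion whose denominator never vanishes.
\end{abstract}

\section*{Introduction}

A sequence is \emph{polynomial recursive} (\emph{polyrec}) if it is one of finitely many sequences whose next values are polynomials in their current values~\cite{CMPPS}. Examples are the Fibonacci numbers, $n!$, and $2^{2^n}$. Allowing rational functions gives the \emph{rational recursive} (\emph{ratrec}) sequences~\cite{CDMP}, such as the Catalan numbers. Proving an identity between such sequences is an instance of the \emph{zeroness problem}. In essence, this problem asks how many initial terms must vanish before all of them do.

The question has been studied in two areas. In automata theory, polyrec sequences are the one-letter case of \emph{polynomial automata}, for which zeroness is Ackermann-complete~\cite{BDSW}. The hardness proof needs at least two letters (cf.~\cite[Remark 32]{Cle26}). For one letter, the best lower bound is \PSPACE~\cite{CDMP}, yet no better upper bound has been available. Clemente~\cite[\S III-F]{Cle25} records the existence of an elementary algorithm as an open problem. In the same work he introduces multivariate polyrec sequences and decides whether their defining equations are \emph{consistent}. That algorithm tests commutativity of a polynomial automaton, and so it is Ackermannian as well.

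In dynamics, Novikov and Yakovenko~\cite{NY} asked how long an orbit of a polynomial map can stay in a hypersurface that it eventually leaves. Their bound is primitive recursive for maps that preserve dimensions, and Ackermannian in general. The same quantity governs algorithms for polynomial loop invariants, where the Ackermannian bound is still the one in use~\cite[Remark 3]{BMP}.

A route to better bounds was proposed in~\cite{CDMP}. A sequence $u$ is \emph{simple ratrec} if there are a \emph{depth} $m$ and polynomials $A,B$ such that, for all $n\in\N$,
\begin{equation}\label{eq:simple}
u_{n+m}=\frac{A(u_n,\dots,u_{n+m-1})}{B(u_n,\dots,u_{n+m-1})},
\end{equation}
where the denominator is nonzero. Zeroness is trivial for such a presentation. The authors conjectured that every ratrec sequence over $\Q$ is simple ratrec, and observed that an efficient proof would improve the complexity of zeroness.

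\subsection*{Contributions}

\subsubsection*{First contribution}
We remove the Ackermann function, with no assumption on the map. We write $b\tet k$ for a tower of $k$ copies of $b$.

\begin{theorem}\label{thm:upper}
Over any field, a polyrec sequence of dimension $k$ and degree $D\ge2$ is zero as soon as its first $(2D^k)\tet k$ terms are. Over $\Q$ and over $\Fp(t)$, zeroness and consistency of multivariate polyrec systems are in \TOWER.
\end{theorem}

The usual analysis follows the descending chain of initial conditions that survive $n$ steps. We follow instead the points that they reach. The proof then rests on a pigeonhole argument for irreducible components. Arguments of this kind occur in~\cite{NY} and in the effective difference Nullstellensatz of Ovchinnikov, Pogudin, and Scanlon~\cite{OPS}. The latter concerns the existence of \emph{some} infinite solution, while we need control of one prescribed orbit.

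\subsubsection*{Second contribution}
The bound is optimal in general.

\begin{theorem}\label{thm:lower}
For every prime $p$, zeroness of univariate polyrec sequences and consistency of bivariate polyrec systems are \TOWER-complete over $\Fp(t)$. Over $\Q$ they are \EXPSPACE-hard.
\end{theorem}

The proof nests counters in the manner of Lipton~\cite{Lip}. Polynomial maps can neither guess nor test for zero, so each counter must compute the zero test of the next one by arithmetic. A tower of vanishing terms also occurs in characteristic zero if the initial values may be complex (Proposition~\ref{prop:complex}). Any elementary bound over $\Q$ must therefore use the arithmetic of $\Q$.

\subsubsection*{Third contribution}
We give such an arithmetic argument. Call a system \emph{\'etale} if the Jacobian determinant of its map is a nonzero constant. This includes every map with a polynomial inverse.

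\begin{theorem}\label{thm:etale}
If an \'etale polyrec system over $\Q$ defines a nonzero sequence, then the first nonzero term has index at most doubly exponential in the size of the system. Zeroness of such systems is in 2-\EXPSPACE.
\end{theorem}

We have not determined whether zeroness is elementary for all systems over $\Q$. The next theorem shows that a positive answer would resolve an open problem in algebraic complexity.

\begin{theorem}\label{thm:permanent}
If the permanent has logspace-uniform constant-free arithmetic formulas of logarithmic depth, then zeroness of polyrec sequences over $\Q$ is \TOWER-complete.
\end{theorem}

\subsubsection*{Fourth contribution}
We prove the conjecture of~\cite{CDMP}.

\begin{theorem}\label{thm:simple}
Every ratrec sequence over $\Q$ is simple ratrec.
\end{theorem}

This was known when the initial values are independent indeterminates~\cite{CDMP}. Equations that are linear in the last term were also known for holonomic sequences~\cite{TW}, and they appear in Sontag's realisation theory~\cite{Son}. The difficulty is to keep the denominator away from zero along a particular orbit.

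\begin{example}\label{ex:falling}
Let $u_n=M(M-1)\cdots(M-n+1)$. Eliminating $n$ from $u_{n+1}=(M-n)u_n$ gives
\[u_nu_{n+2}=u_{n+1}^2-u_nu_{n+1}.\]
This is a simple recursion when $M\notin\N$. When $M\in\N$ it divides by zero, and a different recursion is needed.
\end{example}

Elaborating on this example, we show that \emph{computing} a simple recursion is at least as hard as the Skolem problem (Proposition~\ref{prop:skolem}). Our proof of Theorem~\ref{thm:upper} does not use Theorem~\ref{thm:simple}.

\subsubsection*{Organisation}
After the preliminaries of \S\ref{sec:prelim}, we prove the upper bound in \S\ref{sec:upper} and the lower bounds in \S\ref{sec:lower}. Theorems~\ref{thm:etale} and~\ref{thm:permanent} are proved in \S\ref{sec:Q}, and Theorem~\ref{thm:simple} in \S\ref{sec:simple}. Complex initial values are treated in \S\ref{sec:ext}.

\section{Preliminaries}\label{sec:prelim}

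Let $K$ be a field. A \emph{polyrec system} of \emph{dimension} $k$ and \emph{degree} $D$ consists of a map $F:K^k\to K^k$, given by polynomials of degree at most $D$, and an \emph{initial condition} $c\in K^k$. Its \emph{orbit} is $c_n:=F^n(c)$, and it defines the sequence of first coordinates of the $c_n$. In a \emph{ratrec system} we have $F=P/Q$ for a tuple of polynomials $P$ and a polynomial $Q$, all of degree at most $D$, and we require $Q(c_n)\ne0$ for every $n$.

\begin{lemma}\label{lem:homog}
A ratrec system of dimension $k$ and degree $D$ can be turned in polynomial time into a polyrec system of dimension $k+1$ and degree $D$ whose sequence vanishes at the same indices.
\end{lemma}
\begin{proof}
The map $(x,z)\mapsto z^D\cdot(P(x/z),Q(x/z))$ is polynomial. It sends $z\cdot(c_n,1)$ to $z^DQ(c_n)\cdot(c_{n+1},1)$. Hence the $n$-th point of the orbit of $(c,1)$ is a nonzero multiple of $(c_n,1)$.
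\end{proof}

In particular, the bound of Theorem~\ref{thm:upper} applies to ratrec sequences, with $k+1$ in place of $k$.

A \emph{$d$-variate polyrec system} has $d$ polynomial maps $F_1,\dots,F_d$ and an initial condition $c$~\cite{Cle25}. It is \emph{consistent} if some $x:\N^d\to K^k$ satisfies $x(0)=c$ and $x(n+e_j)=F_j(x(n))$ for all $n$ and $j$, where $e_j$ is the $j$-th unit vector. It then defines the first coordinate of $x$.

In algorithmic statements $K$ is $\Q$, or $\Fp(t)$ for a fixed prime $p$. Polynomials are lists of monomials with exponents in unary. Put $b\tet0:=1$, $b\tet(n+1):=b^{b\tet n}$, and $\tower(n):=2\tet n$. The class \TOWER\ contains the problems solvable in time $\tower(e(n))$ for an elementary function $e$. Completeness refers to elementary reductions, and complete problems are not elementary~\cite{Sch}.

We use the following consequence of B\'ezout's inequality~\cite[Proposition 2.3]{HS}.

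\begin{lemma}\label{lem:bezout}
Over an algebraically closed field, the common zeroes of any family of polynomials in $k$ variables of degree at most $e$, where $e\ge1$, form at most $e^k$ irreducible components.
\end{lemma}

\section{Zeroness problem}\label{sec:upper}

\subsection{The time spent in a variety}

\begin{lemma}\label{lem:escape}
Let $F:K^k\to K^k$ have degree at most $D$, where $D\ge2$, and let $H\subseteq K^k$ be defined by equations of degree at most $D$. If the first $(2D^k)\tet k$ points of an orbit lie in $H$, then the whole orbit does.
\end{lemma}

We may assume that $K$ is algebraically closed and $H\ne K^k$. A bar denotes Zariski closure. Put
\begin{align*}
V_n&:=\{x\mid F^i(x)\in H\text{ for all }0\le i\le n\},\\
V_\infty&:=\textstyle\bigcap_nV_n,\qquad Y_n:=\overline{F^n(V_n)}\subseteq H.
\end{align*}
The set $V_\infty$ is closed, and $F$ maps it into itself. Every irreducible component of $Y_n$ has the form $\overline{F^n(U)}$ for a component $U$ of $V_n$. By Lemma~\ref{lem:bezout}, $Y_n$ thus has at most $D^{k(n+1)}$ components.

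Call an irreducible closed set \emph{transient} if it is not contained in $V_\infty$. Let $\delta(n)$ be the largest dimension of a transient component of $Y_n$, or $-1$ if there is none.

\begin{lemma}[Dimension drop]\label{lem:drop}
If $\delta(n)\ge0$ and $Y_n$ has at most $m$ components, then $\delta(n+m)<\delta(n)$.
\end{lemma}
\begin{proof}
Suppose that $Y_{n+m}$ has a transient component $Z$ of dimension at least $\delta(n)$. Write $Z=\overline{F^{n+m}(U)}$ for a component $U$ of $V_{n+m}$, and let
\[Z_j:=\overline{F^{n+j}(U)},\qquad 0\le j\le m.\]
These sets are irreducible, $Z_{j+1}=\overline{F(Z_j)}$, and $Z_m=Z$. Consequently each $Z_j$ is transient and has dimension at least $\delta(n)$.

Since $F^j(U)\subseteq V_n$, we have $Z_j\subseteq Y_n$. A component of $Y_n$ containing $Z_j$ is transient, so its dimension is at most $\delta(n)$, and hence it equals $Z_j$. Thus $Z_0,\dots,Z_m$ are components of $Y_n$, and $Z_i=Z_j$ for some $i<j$. Now $Z_i\cup\dots\cup Z_{j-1}$ is a subset of $H$ that $F$ maps into itself. It is therefore contained in $V_\infty$, although $Z_i$ is transient.
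\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:escape}]
Let $n_0:=0$ and $n_{i+1}:=n_i+D^{k(n_i+1)}$. Since $\delta(0)\le k-1$, Lemma~\ref{lem:drop} gives $i\le k$ with $\delta(n_i)=-1$. This means that $F^{n_i}(V_{n_i})\subseteq V_\infty$, and so $V_{n_i}=V_\infty$. Finally, $n_{j+1}+1\le(2D^k)^{n_j+1}$ for every $j$, whence $n_i+1\le(2D^k)\tet k$.
\end{proof}

\subsection{Application: Multivariate polyrec sequences}

For $n\in\N^d$ write $F^n:=F_d^{n_d}\circ\dots\circ F_1^{n_1}$. Consistency can be checked on these ordered compositions alone.

\begin{lemma}\label{lem:consistent}
A $d$-variate system is consistent if, and only if, $F_i\circ F_j$ and $F_j\circ F_i$ agree at $F^n(c)$ for all $i,j$ and all $n\in\N^d$.
\end{lemma}
\begin{proof}
Necessity is clear. For sufficiency, put $x(n):=F^n(c)$. We prove $F_j(x(n))=x(n+e_j)$ by induction on $n_1+\dots+n_d$. This holds by definition if $n_l=0$ for all $l>j$. Otherwise, take the largest $l$ with $n_l>0$. Then
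\begin{align*}
F_j(x(n))&=F_jF_l(x(n-e_l))=F_lF_j(x(n-e_l))\\
&=F_l(x(n-e_l+e_j))=x(n+e_j),
\end{align*}
by the definition of $x$, the assumption, the inductive hypothesis, and the definition of $x$ again.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The first claim is Lemma~\ref{lem:escape} for $H=\{x_1=0\}$. For the second, given a variety $H$, define
\[W_d:=H,\qquad W_{j-1}:=\{x\mid F_j^m(x)\in W_j\text{ for all }m\in\N\}.\]
Then $c\in W_0$ if, and only if, $F^n(c)\in H$ for all $n\in\N^d$. Suppose that $D_j\ge2$ bounds the degrees of $F_j$ and of the equations $g$ of $W_j$. By Lemma~\ref{lem:escape}, the polynomials $g\circ F_j^m$ with $m<(2D_j^k)\tet k$ define $W_{j-1}$. Each such step costs $O(k)$ further exponentials, so for an input of size $s$ we obtain equations for $W_0$ in time $\tower(O(dk+s))$.

It remains to test whether $c\in W_0$. For zeroness we take $H=\{x_1=0\}$. For consistency, following Lemma~\ref{lem:consistent}, we take the set of points at which the $F_j$ commute pairwise.
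\end{proof}

\begin{remark}
For the latter choice of $H$, the set $W_0$ consists of all initial conditions that extend to a solution. Whether some complex initial condition does so, and whether all do (cf.~\cite[\S V-C]{Cle25}), can therefore also be decided in \TOWER.
\end{remark}

\section{Counters and lower bounds}\label{sec:lower}

\subsection{Programs}

A \emph{program} over $K$ has finitely many registers, initially $0$, and a numbered list of instructions of three kinds:
\begin{itemize}
\item \emph{assignments} $r:=q$, where $q$ is a polynomial of degree at most $2$ in the registers;
\item \emph{inversions} $r:=1/r$;
\item \emph{jumps} ``if $r=1$ go to $i$; if $r=0$ go to $j$''.
\end{itemize}
The list ends with a jump. The run is \emph{legal} if it never inverts $0$ and only jumps on values in $\{0,1\}$. A legal run is infinite. Note that a program cannot ask whether an arbitrary value is zero.

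\begin{lemma}\label{lem:compile}
A program with a legal run can be translated in polynomial time into a polyrec system of degree $5$ and linear dimension, whose $n$-th term is zero if, and only if, the first register is zero after $n$ steps.
\end{lemma}
\begin{proof}
Add a variable $\ell_i$ for each instruction. It equals $1$ when $i$ is the current instruction, and $0$ otherwise. Let $w:=1+\sum_i\ell_i(r_i-1)$, where $i$ ranges over the inversions and $r_i$ is the register inverted by $i$. Along the run, $w$ is the value about to be inverted if there is one, and $1$ otherwise. In particular $w\neq0$.

Let $q_i$ be the assigned polynomial if $i$ is an assignment, and $1/w$ if it is an inversion. One step of the program is given by
\[r\mapsto r+\sum_{i\text{ writes }r}\ell_i(q_i-r),\qquad \ell_j\mapsto\sum_i\ell_i\theta_{ij}.\]
Here $\theta_{ij}$ indicates whether control passes from $i$ to $j$. It is one of $0$, $1$, $r$, $1-r$, where $r$ is the register tested by $i$. Over the common denominator $w$, this is a ratrec system of degree $5$. Apply Lemma~\ref{lem:homog}.
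\end{proof}

We freely use arithmetic expressions of constant size, and nonrecursive procedures with private registers. The argument of a procedure is copied in and out. Each call site has a flag which is $1$ during the call, and the procedure returns by testing the flags of its call sites. This increases the size of a program only by a constant factor.

\subsection{Counters}

\begin{definition}
A \emph{counter of size $M\ge2$} consists of distinct elements $0=\gamma_0,\gamma_1,\dots,\gamma_{M-1}$ of $K$ and a procedure $\nxt(x)$. When called with $x=\gamma_j$, the procedure runs legally, sets $x$ to $\gamma_{(j+1)\bmod M}$, and returns a bit $b$ which is $1$ exactly when $j=M-1$.
\end{definition}

For instance, $b:=x;\ x:=1-x$ is a counter of size $2$.

A counter of size $M$ provides loops. We set a dedicated register to $0$, call $\nxt$ on it after each execution of the body, and exit when the result is $1$. This repeats the body $M$ times. Placing the call before the body repeats it $M-1$ times. We can therefore decrement $x$ modulo $M$, by calling $\nxt(x)$ $M-1$ times. We can also test whether $x=\gamma_0$, by a decrement followed by $\nxt(x)$.

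We say that a counter \emph{extends} another one if its procedure is a text of constant size with calls to the other procedure.

\begin{lemma}\label{lem:square}
Over $\Q$, a counter of size $M$ extends to one of size $M^2+1$.
\end{lemma}
\begin{proof}
Take $\gamma_j:=j$. The new procedure sets $b:=1$ and $a:=0$. Using two nested loops, it then executes
\[b:=b\cdot(x-a)/(a+1);\quad a:=a+1\]
$M^2$ times. Now $b=\binom{x}{M^2}$, which is $1$ for $x=M^2$ and $0$ for the smaller values. It ends with $x:=(1-b)(x+1)$.
\end{proof}

Over $\Fp(t)$, a single register can hold $M$ bits, and we can read them with the classical polynomials of Carlitz~\cite{Car}. Put $[m]:=t^{p^m}-t$, $E_0(y):=y$, and for $m\ge1$,
\[E_m(y):=\bigl(E_{m-1}(y)^p-E_{m-1}(y)\bigr)/[m].\]

\begin{lemma}\label{lem:carlitz}
If $y\in\Fp[t]$ has degree at most $m$, then $E_m(y)$ is the coefficient of $t^m$ in $y$.
\end{lemma}
\begin{proof}
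With $E_{-1}:=0$, the relation $[m]E_m=E_{m-1}^p-E_{m-1}$ holds for all $m\ge0$. We claim that
\begin{equation}\label{eq:carlitz}
E_m(ty)=tE_m(y)+E_{m-1}(y)^p.
\end{equation}
This is clear for $m=0$. Assuming it for $m$, and omitting the argument $y$, we have
\begin{align*}
[m+1]E_{m+1}(ty)&=t^pE_m^p-tE_m+([m]E_m)^p\\
&=t^{p^{m+1}}E_m^p-tE_m\\
&=[m+1](tE_{m+1}+E_m^p).
\end{align*}
Now $E_0(1)=1$ and $E_m(1)=0$ for $m\ge1$. By~\eqref{eq:carlitz} and induction on $j$, we get $E_j(t^j)=1$ and $E_m(t^j)=0$ for $m>j$. The lemma follows because $E_m$ is $\Fp$-linear.
\end{proof}

\begin{lemma}\label{lem:exp}
Over $\Fp(t)$, a counter of size $M$ extends to one of size $2^M$.
\end{lemma}
\begin{proof}
For $j=\sum_{i<M}j_i2^i$ in binary, let $\gamma_j:=\sum_{i<M}j_it^{M-1-i}$. The new procedure is
\begin{align*}
&b:=1;\ w:=1;\ \rep{M}\{\,w:=tw\,\};\\
&\rep{M}\{\\
&\quad y:=x;\ z:=t;\\
&\quad\rep{M-1}\{\,z:=z^p;\ y:=\tfrac{y^p-y}{z-t}\,\};\\
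&\quad x:=tx-wy+(y+b-2yb);\ \ b:=by\ \}.
\end{align*}
The inner loop divides only by $[1],\dots,[M-1]$, which are nonzero. It leaves in $y$ the value $E_{M-1}(x)$, which is the coefficient of $t^{M-1}$ in $x$ by Lemma~\ref{lem:carlitz}. The last line removes this bit and shifts the others up. It then inserts the exclusive or of $y$ and the carry $b$ as the constant term, and updates the carry. The bits are thus processed from the least significant one on, and after $M$ rounds each is back in its place. This is binary incrementation, and $b$ ends as the overflow bit.
\end{proof}

\subsection{Hardness}

Consider deterministic counter machines, started with all counters at zero. Their halting problem is \TOWER-hard under the promise that the counters stay below $\tower(n)$, with $n$ given in unary~\cite{Sch}. It is \EXPSPACE-hard under the promise that they stay below $2^{2^n}$~\cite{FMR,Lip}.

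\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Start with the counter of size $2$ and apply Lemma~\ref{lem:exp}, or Lemma~\ref{lem:square}, $n$ times. This gives a counter of size at least $\tower(n)$, respectively $2^{2^n}$, with a text of size $O(n)$. Its increments, decrements, and zero tests simulate the given machine legally. If the machine halts, the program sets its first register, otherwise unused, to $1$ and idles. The sequence of Lemma~\ref{lem:compile} is nonzero if, and only if, the machine halts. Both classes are closed under complement, so zeroness is hard for them.

To reduce zeroness of $(F,c)$ to consistency, take the initial condition $(c,0,0)$ and the maps
\begin{align*}
F_1(x,y,z)&:=(F(x),y+x_1,z),\\
F_2(x,y,z)&:=(x,y,z+y).
\end{align*}
They commute at a point exactly when $x_1=0$ there, so the reduction is correct by Lemma~\ref{lem:consistent}. Membership in \TOWER\ is Theorem~\ref{thm:upper}.
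\end{proof}

\begin{remark}\label{rem:long}
Consider the program that runs one empty loop and then sets its first register to $1$. It gives systems of degree $5$ and dimension $k$ whose first nonzero term has index at least $\tower(\Omega(k))$ over $\Fp(t)$, and at least $2^{2^{\Omega(k)}}$ over $\Q$.
\end{remark}

\section{Zeroness over the rationals}\label{sec:Q}

\subsection{\'Etale systems}

The exponential in Lemma~\ref{lem:drop} is the time spent waiting for a component to recur. We avoid the wait by measuring proximity to the orbit with a valuation that is itself invariant under the dynamics. It comes from the $p$-adic interpolation of orbits of Bell, Ghioca, and Tucker~\cite{BGT}, in the form given by Poonen~\cite{Poo}. We combine it with a descent through components, in the style of algebraic independence theory~\cite{NP}.

\subsubsection{An invariant valuation}
Fix an odd prime $p$ with valuation $v_p$. Let $R$ be the ring of rationals whose denominator is prime to $p$, and let $y=(y_1,\dots,y_k)$. Consider a map $G\in R[y]^k$ with $G\equiv y\pmod p$.

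\begin{lemma}\label{lem:valuation}
There is a function $v:R[y]\to\N\cup\{\infty\}$, equal to $v_p$ on constants, such that for all $q,q'\in R[y]$:
\begin{enumerate}
\item $v(qq')=v(q)+v(q')$ and $v(q+q')\ge\min(v(q),v(q'))$;
\item $v(q\circ G)=v(q)$;
\item $v(q)\le v_p(q(0))$;
\item if $q(G^n(0))=0$ for all $n<N$, then $v(q)\ge N/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The linear operator $\Delta q:=q\circ G-q$ maps $R[y]$ into $pR[y]$. Put
\[\Phi_q(T):=\sum_{m\ge0}(\Delta^mq)(0)\binom Tm.\]
The coefficients of the $m$-th summand have valuation at least $m-v_p(m!)\ge m/2$. Hence $\Phi_q$ is a power series over the $p$-adic integers whose coefficients tend to $0$. By Strassmann's theorem, such a series is determined by its values on $\N$. Expanding $(1+\Delta)^n$ gives $\Phi_q(n)=q(G^n(0))$. It follows that $q\mapsto\Phi_q$ is a ring homomorphism, and that $\Phi_{q\circ G}(T)=\Phi_q(T+1)$.

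Let $v(q)$ be the least valuation of a coefficient of $\Phi_q$. Property 1 is Gauss's lemma. Property 2 holds because neither of the substitutions $T\mapsto T\pm1$ can lower the least valuation. Property 3 holds because $\Phi_q(0)=q(0)$. Under the assumption of property 4, $(\Delta^mq)(0)=0$ for all $m<N$, and the bound follows.
\end{proof}

\subsubsection{Descent}
A finite set $E\subseteq\Z[y]$ has \emph{measure at most $S$} if $S\ge2$ bounds its cardinality, its degrees, and the bit lengths of its coefficients. Write $Z(E)$ for its set of complex zeroes. We need two standard estimates. There is $\kappa=(2k)^{O(1)}$ such that, for all $E$ of measure at most $S$:
\begin{itemize}
\item[(a)] $Z(E)$ has at most $S^\kappa$ irreducible components over $\Q$, and each is the zero set of a set of measure at most $S^\kappa$ (Chistov and Grigoriev~\cite{Chi,Gri}).
\item[(b)] If $q\in\Z[y]$ has measure at most $S$ and vanishes on $Z(E)$, then $\alpha q^e$ lies in the ideal of $\Z[y]$ generated by $E$, for positive integers $\alpha,e$ with $\log_2\alpha\le S^\kappa$ and $e\le S^\kappa$. This is the arithmetic Nullstellensatz~\cite{KPS} applied to $E\cup\{1-zq\}$.
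\end{itemize}

\begin{lemma}\label{lem:descent}
Let $h\in\Z[y]$, and let $w$ be an integer prime to $p$ such that $wG\in\Z[y]^k$. Suppose that $h$, $w$, and the coordinates of $wG$ have measure at most $S$. There is $N\le S^{(2k)^{O(k)}}$ such that, if $h(G^n(0))=0$ for all $n<N$, then $h(G^n(0))=0$ for all $n$.
\end{lemma}
\begin{proof}
Let $\lambda=(2k)^{O(1)}$ be sufficiently large, and put
\[S_i:=S^{\lambda^i},\quad B:=S_{k+1},\quad N_i:=B^{3(k-i)+4},\quad N:=2N_0.\]
Lemma~\ref{lem:valuation}(4) gives $v(h)\ge N_0$. We construct sets $E_i$ with three properties:
\begin{itemize}
\item $E_i$ has measure at most $S_i$;
\item $Z(E_i)$ is nonempty, irreducible over $\Q$, and of dimension at most $k-i$;
\item $v(q)\ge N_i$ for all $q\in E_i$.
\end{itemize}
Start with $E_0:=\emptyset$. Given $E_i$, where necessarily $i\le k$, let
\[E:=E_i\cup\{h\}\cup\{w^{S_i}\cdot(q\circ G)\mid q\in E_i\}\subseteq\Z[y].\]
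By Lemma~\ref{lem:valuation}(2), $v\ge N_i$ on $E$, and hence on the ideal it generates. If $Z(E)=Z(E_i)$, we stop.

Otherwise, use (a) to obtain sets $E^{(1)},\dots,E^{(r)}$ defining the components of $Z(E)$, where $r\ge0$. These components have smaller dimension than $Z(E_i)$. Choose $q_j\in E^{(j)}$ with $v(q_j)$ minimal. The product $q:=q_1\cdots q_r$ vanishes on $Z(E)$, so (b) provides $\alpha$ and $e$. Each of these constructions raises the measure to a power $(2k)^{O(1)}$. We can thus fix $\lambda$ so that $r$, $e$, $\log_2\alpha$, and the measures of the $E^{(j)}$ are all at most $S_{i+1}\le B$. Now
\[N_i\le v(\alpha q^e)\le B+B\cdot\bigl(v(q_1)+\dots+v(q_r)\bigr).\]
Therefore $r\ge1$, and for some $j$ we have
\[v(q_j)\ge(N_i-B)/B^2\ge N_{i+1}.\]
We take $E_{i+1}:=E^{(j)}$.

Since the dimension drops at each step, we stop at some $i\le k$. Then $h$ vanishes on $Z(E_i)$, and $G$ maps $Z(E_i)$ into itself. For $q\in E_i$, the integer $q(0)$ has at most $B$ bits. By Lemma~\ref{lem:valuation}(3) it is divisible by $p^{N_i}$, and $N_i>B$, so it is $0$. Thus $Z(E_i)$ contains the origin, and hence its entire orbit.
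\end{proof}

\subsubsection{Good primes}
An odd prime $p$ is \emph{good} for a system $(F,c)$ if it divides no denominator of $F$ or $c$, and the Jacobian determinant of $F$ at $c_n$ is nonzero modulo $p$ for all large $n$. The map need not be invertible. For instance, $3$ is good for the system $x\mapsto x^2$, $c=2$, which defines $2^{2^n}$.

\begin{lemma}\label{lem:good}
Let $p$ be good for a system of size $s\ge2$ and dimension $k$. If its sequence is nonzero, then it has a nonzero term of index at most $s^{p^{O(k^2)}}$.
\end{lemma}
\begin{proof}
There are $b_0\le p^{2k}$ and $1\le a_0\le p^{2k}$ such that $c_{n+a_0}\equiv c_n\pmod{p^2}$ for all $n\ge b_0$. Let $a:=a_0\cdot|\mathrm{GL}_k(\Fp)|$, and fix $b$ with $b_0\le b<b_0+a$. The Jacobian matrix of $F^{a_0}$ at $c_b$ is invertible modulo $p$, because $p$ is good and the orbit is periodic modulo $p$ from $b_0$ on. By the chain rule, the Jacobian matrix of $F^a$ at $c_b$ is the identity modulo $p$. Moreover, $F^a(c_b)\equiv c_b\pmod{p^2}$. Taylor expansion now shows that
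\[G(y):=\bigl(F^a(c_b+py)-c_b\bigr)/p\]
lies in $R[y]^k$ and satisfies $G\equiv y\pmod p$.

We have $c_{b+an}=c_b+pG^n(0)$. Let $h$ be the first coordinate of $c_b+py$, with its denominator cleared. Lemma~\ref{lem:descent} applies with $S=s^{O(a+b)}=s^{p^{O(k^2)}}$. If the first $b_0+a+aN$ terms of the sequence vanish, it shows that the sequence vanishes on $b+a\N$ for every such $b$, and therefore everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:etale}]
Multiply all denominators of the system by the numerator of its Jacobian determinant. The result is a nonzero integer with $s^{O(1)}$ bits. Some odd prime $p\le s^{O(1)}$ does not divide it, and this prime is good. Lemma~\ref{lem:good} gives the doubly exponential bound.

The numerator of the $n$-th term has $s^{O(n)}$ bits. If it is nonzero, then it is nonzero modulo some prime with $O(n\log s)$ bits that divides no denominator of the system. We can try all relevant indices and primes in doubly exponential space.
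\end{proof}

\subsection{Arbitrary systems and the permanent}

A \emph{register program} is a sequence of assignments $r:=a\circ b$, where $\circ\in\{+,-,\cdot\}$ and $a,b$ are registers, input variables, or the constant $1$. Registers start at $0$, and the result is left in the first one. Call a family of polynomials $(P_m)$ \emph{easy} if it has register programs with a bounded number of registers, and these can be printed from $1^m$ in logarithmic space. By the construction of Ben-Or and Cleve~\cite{BC}, every family with logspace-uniform constant-free formulas of logarithmic depth is easy.

Theorem~\ref{thm:permanent} follows from the next two lemmas. They concern the polynomials
\[Q_m(x):=(x+1)(x+2)\cdots(x+2^m),\]
which are hard to compute according to the $\tau$-conjecture of Shub and Smale~\cite{SS}.

\begin{lemma}\label{lem:pochhammer}
If $(\alpha_mQ_m)$ is easy for some nonzero integers $\alpha_m$, then zeroness over $\Q$ is \TOWER-complete.
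\end{lemma}
\begin{proof}
We extend a counter of size $m+2$ to one of size $2^m+1$. A logspace machine can be simulated by a two-way finite automaton with finitely many heads~\cite{Har}. On input $1^m$ with endmarkers, each head has $m+2$ positions, so the given counter can simulate it. The register programs use only finitely many different assignments. We simulate the machine that prints them, and we execute each assignment as soon as it is printed. This is a procedure of constant size that evaluates $\alpha_mQ_m$.

Take $\gamma_j:=j$ for $0\le j\le 2^m$, and let the new procedure be
\[b:=\frac{\alpha_mQ_m(x-2^m)}{\alpha_mQ_m(0)};\qquad x:=(1-b)(x+1).\]
It is correct because $b=\binom{x}{2^m}$. Start with the counter of size $5$ from Lemma~\ref{lem:square}, for which $m=3$. Each extension replaces $m$ by $2^m-1$, so $n$ extensions reach a size of at least $\tower(n)$. We conclude as in the proof of Theorem~\ref{thm:lower}.
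\end{proof}

The second lemma is a uniform, bounded-register version of an argument of B\"urgisser~\cite{Bur}.

\begin{lemma}
If the permanent is easy, then so is $(\alpha_mQ_m)$ for some nonzero integers $\alpha_m$.
\end{lemma}
\begin{proof}
Consider a matrix with bounded integer entries. In logarithmic space, we can run the program for its permanent modulo any prime of logarithmic bit length. Chinese remaindering is in logarithmic space as well~\cite{HAB}, so we obtain the permanent itself. Valiant's reduction~\cite{Val1} is a logspace reduction, and thus $\mathsf{PP}=\mathsf L$. Consequently the counting hierarchy equals $\mathsf P$, and every function computable in polynomial time is computable in logarithmic space. It is therefore enough to print the required programs in polynomial time.

Let $\mu:=2m+2$. The degree of $Q_m$ and the bit lengths of its coefficients are below $2^\mu$. Hence
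\[Q_m(x)=\sum_{0\le a,b<2^\mu}\beta_m(a,b)\,x^a2^b,\]
where $\beta_m(a,b)$ is bit $b$ of the coefficient of $x^a$. These coefficients are elementary symmetric functions of $1,\dots,2^m$. Their bits are decidable in the counting hierarchy when $2^m$, $a$, and $b$ are written in binary~\cite[\S3]{Bur}. So we can construct a Boolean circuit for $\beta_m$ in polynomial time.

Valiant's algebraic completeness proof~\cite{Val2}, in its constant-free form~\cite{Koi}, turns any Boolean circuit $C$ in polynomial time into a matrix whose permanent is a power of $2$ times
\[\sum_{w}C(w)\prod_iz_i^{w_i},\]
where $w$ ranges over the inputs of $C$. The entries are bounded integers, or bounded integer multiples of the variables $z_i$. Apply this to $\beta_m$. Substitute $x^{2^i}$ for the variable of bit $i$ of $a$, and $2^{2^i}$ for the variable of bit $i$ of $b$. The permanent becomes a nonzero multiple of $Q_m$. Finally, take the register program for the permanent, and compute each entry by repeated squaring whenever it is read. This needs a bounded number of additional registers.
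\end{proof}

\section{Simple recursions}\label{sec:simple}

\subsection{Regular indices}

Fix a ratrec system over $\Q$, with orbit $(c_n)$ and sequence $u$. Let $\RR\subseteq\Q^\N$ be the ring of sequences $n\mapsto P(c_n)/Q(c_n)$, where $P,Q$ are polynomials and $Q$ has no zero on the orbit. It is a localisation of a finitely generated $\Q$-algebra, so it is Noetherian. It has no nonzero nilpotents, and its nowhere vanishing elements are invertible. The recursion thus shows that $\RR$ is closed under the shift $(\sigma f)(n):=f(n+1)$.

Consider the subrings
\[S_m:=\Q[u,\sigma u,\dots,\sigma^{m-1}u],\qquad S:=\textstyle\bigcup_mS_m.\]
We seek $m$ and a nowhere vanishing $b\in S_m$ with $b\cdot\sigma^mu\in S_m$. We first solve a stronger problem at each index separately.

\begin{definition}
An index $n$ is \emph{$m$-regular} if for every $f\in S$ there is $b\in S_m$ such that $bf\in S_m$ and $b(n)\ne0$.
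\end{definition}

An $m$-regular index is also $(m+1)$-regular. Since the definition speaks of all of $S$, regularity moreover propagates backwards.

\begin{lemma}\label{lem:back}
If $n+1$ is $m$-regular, then $n$ is $(m+1)$-regular.
\end{lemma}
\begin{proof}
The sequences $f$ that admit $b\in S_{m+1}$ with $bf\in S_{m+1}$ and $b(n)\ne0$ form a $\Q$-algebra containing $u$. Shifting the relations provided by the assumption shows that this algebra contains $\sigma S$. Together, $u$ and $\sigma S$ generate $S$.
\end{proof}

We use two facts of commutative algebra~\cite[Theorems 24.1 and 7.5]{Mat}. \emph{Generic freeness} says that a finitely generated algebra over a Noetherian domain $A$ becomes free over $A$ after inverting one nonzero element of $A$. Secondly, a flat local homomorphism of local rings $A\to A'$ is faithfully flat, and so $bA'\cap A=bA$ for every $b\in A$.

\begin{lemma}\label{lem:generic}
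If $u$ satisfies no linear recursion with constant coefficients, then there are $m\in\N$ and $g\in\RR$ such that $g$ has infinite support and every index in its support is $m$-regular.
\end{lemma}
\begin{proof}
Let $\pp_1,\dots,\pp_r$ be the minimal primes of $\RR$, and let $\qq_i:=\pp_i\cap S$. Both families have intersection $0$. If $S/\qq_i=\Q$ for all $i$, then $S$ has finite dimension over $\Q$, and $u$ satisfies a linear recursion. We can therefore choose $\qq=\qq_i$ minimal under inclusion subject to $S/\qq_i\ne\Q$. Put $\pp:=\pp_i$. The ideals $\qq_j$ with $S/\qq_j=\Q$ are maximal, so $\qq$ is minimal among all the $\qq_j$.

For every $\qq_j\ne\qq$, pick an element of $\qq_j\setminus\qq$. Their product $e\in S\setminus\qq$ satisfies $e\qq=0$. In the same way we find $e'\in\RR\setminus\pp$ with $e'\pp=0$.

In the rest of the proof a bar denotes reduction modulo $\pp$. The fraction field of $\bar S$ is contained in that of $\bar\RR$, so it is finitely generated over $\Q$. Choose $m$ such that $e\in S_m$ and $\bar S_m$ has the same fraction field as $\bar S$. The domain $\bar\RR$ is a localisation of a finitely generated $\bar S_m$-algebra. By generic freeness, it becomes flat over $\bar S_m$ after inverting some $e''\in S_m\setminus\qq$. Let $g:=ee'e''$, and note that $g\notin\pp$.

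Suppose that $g$ has finite support $I$. For every $f\in S$ we then have $g\cdot\prod_{n\in I}(f-f(n))=0$, so $f$ is constant modulo $\pp$. This contradicts $S/\qq\ne\Q$. Hence the support is infinite.

Now let $g(n)\ne0$. Since $e'(n)\ne0$, all elements of $\pp$ vanish at $n$, so evaluation at $n$ is defined on $\bar\RR$. Let $A$ and $A'$ be the localisations of $\bar S_m$ and $\bar\RR$ at the kernel of this evaluation. Since $e''(n)\ne0$, the local homomorphism $A\to A'$ is flat.

Take $f\in S$, and write $\bar f=\bar a_0/\bar b_0$ with $a_0,b_0\in S_m$. Then $\bar a_0\in\bar b_0A'\cap A=\bar b_0A$, and so $\bar f\in A$. This means that $bf-a\in\qq$ for some $a,b\in S_m$ with $b(n)\ne0$. Multiplying by $e$ gives $(eb)f=ea\in S_m$, where $eb\in S_m$ does not vanish at $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
A linear recursion is simple, so we may take $m$ and $g$ from Lemma~\ref{lem:generic}. Since $\RR$ is Noetherian, some shift $\sigma^\ell g$ lies in the ideal generated by $g,\dots,\sigma^{\ell-1}g$. Any $\ell$ consecutive zeroes of $g$ would thus be followed only by zeroes, which is impossible. Hence for every $n$ there is $j<\ell$ with $g(n+j)\ne0$. By Lemma~\ref{lem:back}, every index is $M$-regular for $M:=m+\ell$.

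The set $\{b\in S_M\mid b\cdot\sigma^Mu\in S_M\}$ is an ideal of the Noetherian ring $S_M$. Let $b_1,\dots,b_r$ generate it. By regularity, these sequences have no common zero. Their values are rational, so $b_1^2+\dots+b_r^2$ vanishes nowhere. It belongs to the ideal, which gives~\eqref{eq:simple} with depth $M$.
\end{proof}

\subsection{Effectiveness}

A simple recursion has depth at least the index of the first nonzero term. By Remark~\ref{rem:long}, doubly exponential depth is sometimes necessary over $\Q$. There is also an obstacle to finding the recursion. The \emph{Skolem problem} asks whether an integer linear recursive sequence has a zero term, and its decidability is a long-standing open question.

\begin{proposition}\label{prop:skolem}
If a simple recursion can be computed from every polyrec system over $\Q$, then the Skolem problem is decidable.
\end{proposition}
\begin{proof}
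Given an integer linear recursive sequence $f$, define the polyrec sequence $u_0:=1$, $u_{n+1}:=2^nf_nu_n$. Compute a recursion~\eqref{eq:simple} for it, with integer coefficients. We claim that $f$ has a zero if, and only if, $B(0,\dots,0)\ne0$.

If $f$ has a zero, then $u$ is eventually zero, so $B(0,\dots,0)\ne0$.

If $f$ has no zero, then $|u_n|\ge2^{n(n-1)/2}$. The entries of $\rho_n:=(u_n,\dots,u_{n+m})/u_n$ are integers of absolute value $2^{O(n)}$. Let $C_i$ be the homogeneous part of degree $i$ of the polynomial $y_mB(y_0,\dots,y_{m-1})-A(y_0,\dots,y_{m-1})$. Then $\sum_iC_i(\rho_n)u_n^i=0$. For large $n$ we have $|u_n|>\sum_i|C_i(\rho_n)|$, which forces all the integers $C_i(\rho_n)$ to vanish. If $B(0,\dots,0)\ne0$, then $C_1$ is a nontrivial linear recursion that $u$ eventually satisfies. This contradicts the growth of $u$.
\end{proof}

\section{Extensions}\label{sec:ext}

We finish by showing that Theorem~\ref{thm:etale} fails for complex initial conditions. Hence the height of the tower in Lemma~\ref{lem:escape} is optimal up to a constant factor in characteristic zero as well, even for invertible maps.

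\begin{proposition}\label{prop:complex}
For every $n\ge1$ there is an \'etale system of dimension and degree $O(n)$, with integer coefficients and a complex initial condition, whose sequence is nonzero but begins with $\tower(n)$ zeroes.
\end{proposition}
\begin{proof}
A \emph{clock of period $M$} is a sequence of complex vectors $(x_j)_{j\in\N}$, together with integer polynomial maps $F^+,F^-$ and integer polynomials $e^+,e^-$, subject to two conditions. First, $F^+(x_j)=x_{j+1}$ and $F^-(x_{j+1})=x_j$. Second, $e^+(x_j)$ and $e^-(x_{j+1})$ both equal $1$ if $M$ divides $j$, and $0$ otherwise. In the former case we call the step from $j$ to $j+1$ a \emph{tick}. The sequence $x_j:=j\bmod2$ is a clock of period $2$.

Given a clock of period $M$, let $L$ be the $(M+1)$-st Fibonacci number, and let $\zeta$ be a primitive $2L$-th root of unity. Put
\[g(z):=\begin{pmatrix}z&1\\0&z^{-1}\end{pmatrix},\qquad\varphi(A,B):=(B,AB).\]
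On matrices of determinant $1$, the map $\varphi$ has a polynomial inverse. Moreover, the second component of $\varphi^{M-1}(g,g)$ is $g^L$.

Adjoin constant coordinates $\zeta,\zeta^{-1},L^{-1}$, a bit $s$ starting at $0$, and matrices $(A,B)$ starting at $\varphi^{M-1}(g(1),g(1))$. A step that is not a tick applies $\varphi$ if $s=0$, and $\varphi^{-1}$ if $s=1$. A tick flips $s$. If $s$ was $1$, it also multiplies the two diagonal entries of each matrix by $\zeta$ and $\zeta^{-1}$, respectively. Each of these operations and its inverse is polynomial. The applicable case is selected by $s$ and $e^+$ going forwards, and by $s$ and $e^-$ going backwards. This defines the new maps $F^\pm$.

At time $2Mi$ we have $s=0$ and $B=g(\zeta^i)^L$. The upper right entry $B_{12}=\sum_{0\le a<L}\zeta^{i(L-1-2a)}$ equals $\pm L$ if $L$ divides $i$, and $0$ otherwise. Therefore the polynomials
\[e^+\cdot(1-s)\cdot(L^{-1}B_{12})^2\quad\text{and}\quad e^-\cdot s\cdot(L^{-1}B_{12})^2\]
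complete a clock of period $2ML\ge2\cdot2^{M/2}$. Dimension and degree have grown by an additive constant. After $n$ rounds the period is at least $2\cdot\tower(n)$.

For the last clock, consider the map
\[(z,x,x')\mapsto\bigl(z+e^+(x),\ F^+(x)+F^-(x)-x',\ x\bigr).\]
It has a polynomial inverse, and it sends $(x_j,x_{j-1})$ to $(x_{j+1},x_j)$ in the last two components. Started at $(0,x_1,x_0)$, its first coordinate stays $0$ for a whole period and then becomes $1$.
\end{proof}

\end{document}
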